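# Strong approximation of the empirical process: the exact rate for the Kiefer process, and polylogarithmic rates in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Komlós, Major and Tusnády approximated the sequential empirical process by a Kiefer process with error $O(\log^2 n)$. Tusnády obtained the same error for the bivariate uniform empirical process. We prove that the optimal error in both problems has order exactly $(\log n)^{3/2}$. For an arbitrary distribution on $\mathbb R^d$ we construct a Kiefer approximation with error $O((\log n)^{d+1/2})$; the previous bound was $n^{1/3}$ times a power of $\log n$.

## 1. Results

Let $Y_1,Y_2,\dots$ be i.i.d. in $\mathbb R^d$ with distribution function $F$. An *$F$-bridge* is a centred Gaussian process with covariance $F(y\wedge y')-F(y)F(y')$. With i.i.d. $F$-bridges $B_i$, put
$$\mathbb S_k(y)=\sum_{i\le k}\big(1_{Y_i\le y}-F(y)\big),\qquad \mathbb K_k(y)=\sum_{i\le k}B_i(y).$$
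Thus $\mathbb K$ is the Kiefer process. The strong approximation problem is to couple $\mathbb S$ and $\mathbb K$ so as to minimise
$$\Delta_n=\|\mathbb S_n-\mathbb K_n\|_\infty\qquad\text{or}\qquad \Delta_n^*=\max_{k\le n}\Delta_k .$$

### Previous results

For $d=1$, Komlós, Major and Tusnády [KMT] proved that the optimal order of $\Delta_n$ is $\log n$, and obtained $\Delta_n^*=O(\log^2n)$. Tusnády [T] obtained $\Delta_n=O(\log^2 n)$ for the uniform law on the square. See [CL] for refinements of both results.

In higher dimensions the known bounds are powers of $n$. For the uniform law, Massart [M] and Rio [R] bound $\Delta_n$ by $n^{1/2-1/(2d)}$ up to logarithms. For every $F$, Dedecker, Merlevède and Rio [DMR] bound $\Delta_n^*$ by $n^{1/3}$ up to logarithms. Beck [Be] proved the lower bound $(\log n)^{(d-1)/2}$. Recent accounts are in [CY, CMU].

The table compares the best bounds known to me with those proved here, for uniform $F$.

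| Problem | Previous lower | Previous upper | This paper |
|---|---|---|---|
| $\Delta_n^*$, $d=1$ | $\log n$ | $\log^2n$ | exactly $\log^{3/2}n$ |
| $\Delta_n$, $d=2$ | $\log n$ | $\log^2n$ | exactly $\log^{3/2}n$ |
| $\Delta_n$, $d\ge3$ | $\log^{(d-1)/2}n$ | $n^{1/3}\log^{O(1)}n$ | between $\log^{d-1}n$ and $\log^{d-1/2}n$ |
| $\Delta^*_n$, $d\ge2$ | as for $\Delta_n$ | $n^{1/3}\log^{O(1)}n$ | between $\log^{d}n$ and $\log^{d+1/2}n$ |

### New results

The constants $C,c>0$ depend only on $d$.

**Theorem 1.** Let $d\ge1$ and let $F$ be arbitrary. For every $n\ge2$ there is a coupling such that
$$P\big(\Delta_n^*>C(\log n)^{d-1/2}(\log n+x)\big)\le e^{-x}\qquad(x\ge0).$$
There is also a coupling of the infinite sequences with $\Delta_n^*=O((\log n)^{d+1/2})$ almost surely.

**Theorem 2.** Let $d\ge2$ and let $F$ be uniform on $[0,1]^d$. For every $n\ge2$ there is a coupling such that
$$P\big(\Delta_n>C(\log n)^{d-3/2}(\log n+x)\big)\le e^{-x}\qquad(x\ge0).$$

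**Theorem 3.** Let $F$ be uniform on $[0,1]^d$ and let $n$ be large. Under every coupling, with probability at least $1-n^{-2}$,
$$\Delta_n^*\ge c(\log n)^{3/2}\ \text{ if }d=1,\qquad \Delta_n\ge c(\log n)^{3/2}\ \text{ if }d=2 .$$

**Theorem 4.** In the same sense, $\Delta_n\ge c(\log n)^{d-1}$ for $d\ge3$, and $\Delta_n^*\ge c(\log n)^d$ for $d\ge2$.

Theorem 4 is a short consequence of a small-deviation estimate from a recent preprint [W]. Theorems 1–3 do not depend on that estimate. In the last two rows of the table a factor $\sqrt{\log n}$ remains open.

### Method and credit

The upper bounds start from an idea of Prodhomme [P]. The fluctuations of a stable population process and their Gaussian approximation are obtained by applying the same contracting linear flow to two noises. If the noises are coupled afresh as time passes, the flow damps the old coupling errors.

We realise the sample as the equilibrium of such a system, with the heat flow as the contraction. The synchronous coupling of Brownian noises in [P] is too weak here. We replace it by a rotation that depends on the configuration (Lemma 5).

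Comparing a martingale with one of deterministic covariation follows Eldan, Mikulincer and Zhai [EMZ]. Treating one coordinate as an ordering and factorising the others follows Nikolov [Ni]. Lemma 5 uses a paraproduct decomposition and a linear relative of the self-balancing walk [ALS]. The measures in Section 5 play the role of the Riesz products of discrepancy theory.

Tusnády's *combinatorial* discrepancy problem, recently settled (see [Wei, W]), is a different question.

## 2. Conventions and standard tools

Write $Z=O_*(a)$ if $P(|Z|>Ca(\log n+x))\le e^{-x}$ for all $x\ge0$. This property is preserved by sums of boundedly many terms and by maxima of $n^{O(1)}$ terms, whatever their dependence. We freely glue couplings along a common marginal.

Every random vector can be written as $(F_l^{-1}(U^{(l)}))_{l\le d}$, where the $F_l$ are its marginal distribution functions and each $U^{(l)}$ is uniform. We may therefore assume that $F$ lives on $[0,1]^d$ and has uniform marginals. Its bridges are then continuous.

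We use three standard facts.

**(S)** A *slab* restricts one coordinate to an interval $((j-1)/n,j/n]$. For a sample of size $n$, the largest number of points in a slab is $O_*(1)$.

**(G)** Let $\zeta$ be a continuous centred Gaussian process on $[0,1]^k$ with $E(\zeta(t)-\zeta(t'))^2\le C|t-t'|$. Then $\sup_t|\zeta(t)-\zeta(0)|$ is subgaussian with bounded scale. This follows from Dudley's bound and Gaussian concentration.

**(T)** Talagrand's inequality [Bo]. Let $\xi_i$ be i.i.d. Euclidean vectors with $\|\xi\|\le U$, and with $E\langle h,\xi\rangle^2\le\varsigma^2$ for every unit vector $h$. With probability at least $1-e^{-L}$,
$$\Big\|\sum_{i\le n}(\xi_i-E\xi)\Big\|\le C\Big(\sqrt{nE\|\xi\|^2}+\varsigma\sqrt{nL}+UL\Big).$$

## 3. Comparing a sample covariance with its mean

For positive semidefinite $q\times q$ matrices, let
$$\rho(\Sigma,\Sigma')=\inf\max_{f\le q}|a_f-b_f|.$$
The infimum is over families $(a_f)$ and $(b_f)$ in a Euclidean space with Gram matrices $\Sigma$ and $\Sigma'$.

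Suppose vectors $a_f\in\mathbb R^n$ with Gram matrix $\Sigma$ are given. After an isometry, the infimum may be computed with these vectors, padded with $q$ zeros. The $b_f$ are then the rows of $\Sigma'^{1/2}O$, where $O$ is a $q\times(n+q)$ matrix with orthonormal rows. Restricting $O$ to a countable dense set shows that near-minimisers can be chosen measurably.

**Lemma 5.** Let $Z=(z,v)$ be random, where $z\in\{1,\dots,m\}$ and $v$ lies in the unit ball of a Hilbert space. Consider $q$ functions of the form
$$f(z,v)=1_{z\le j}\langle u,v\rangle,\qquad |u|\le1 .$$
Let $Z_1,\dots,Z_n$ be independent copies of $Z$, with $n\ge2$, and put $\hat\Sigma_{fg}=\sum_if(Z_i)g(Z_i)$. There is an absolute constant $C$ such that, for all $L\ge\log(2n)$,
$$P\big(\rho(\hat\Sigma,E\hat\Sigma)^2>CL\big)\le2qe^{-L}.$$

**Proof.** Since $\rho^2\le4n$, we may assume $L<n/2$. Projecting $v$ onto the span of the vectors $u$, we may assume that it is finite dimensional. Put $\Gamma_l=E[1_{z=l}vv^T]$. Almost surely $v\in\operatorname{ran}\Gamma_z$, and we consider only such points.

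Let $H\subset L^2(\text{law of }Z)$ be the space of functions $h(z,v)=\langle c_z,v\rangle$. It is the orthogonal sum of the subspaces $H_l$ of functions supported on $\{z=l\}$. We have $h(Z)=\langle h,k_Z\rangle$, where $k_Z\in H_z$ has coefficient $\Gamma_z^+v$ and $\Gamma_z^+$ is the pseudoinverse.

*Step 1: a monotone family of operators.* Define $T$ on $H$ by its action on coefficients:
$$(Tc)_l=\tfrac12\Gamma_lc_l+\sum_{l'>l}\Gamma_{l'}c_{l'} .$$
Then $\langle h,Th\rangle=\frac12|\sum_l\Gamma_lc_l|^2\ge0$. Hence, for $t>0$, the resolvent $R_t=(I+tT)^{-1}$ satisfies
$$\|R_th\|^2+\|h-R_th\|^2\le\|h\|^2. \tag{1}$$
The operators
$$Q_t=R_t^*R_t=\big(I+t(T+T^*)+t^2TT^*\big)^{-1}$$
lie between $0$ and $I$ and decrease in $t$. We claim that, for each of the given functions $f$,
$$\|Q_tf\|^2\le 1/t,\qquad \langle k_Z,(I-Q_t)k_Z\rangle\le t,\qquad |Q_tf(Z)|\le2. \tag{2}$$

The coefficients $c_l$ of $R_tf$ vanish for $l>j$. For $l\le j$ they are given by the backward recursion
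$$w_j=u,\qquad c_l=(I+t\Gamma_l/2)^{-1}w_l,\qquad w_{l-1}=w_l-t\Gamma_lc_l .$$
Here $c_l=(w_l+w_{l-1})/2$, so $|w_l|^2-|w_{l-1}|^2=2t\langle c_l,\Gamma_lc_l\rangle$. It follows that $|c_l|\le1$ and $\|R_tf\|^2\le1/(2t)$. Since $R_t^*$ is a contraction, the first bound in (2) follows.

The operator $T$ is block triangular. Its diagonal block $T_z$ is positive semidefinite, and $\langle k_Z,T_zk_Z\rangle=|v|^2/2$. The $H_z$-component of $R_tk_Z$ is $(I+tT_z)^{-1}k_Z$. The inequality $(1+x)^{-2}\ge1-2x$ therefore gives $\|R_tk_Z\|^2\ge\|k_Z\|^2-t$. This is the second bound.

By (1) we also get $\|k_Z-R_tk_Z\|^2\le t$. Hence
$$|Q_tf(Z)|=|\langle R_tf,R_tk_Z\rangle|\le|R_tf(Z)|+\sqrt t\,\|R_tf\|\le2 .$$

*Step 2: the rotation.* Let $J=\lfloor\log_2(n/L)\rfloor$. Put $A_0=I$, $A_j=Q_{2^j}$ for $1\le j\le J$, and $A=A_J$. Define
$$D_j=A_{j-1}-A_j,\qquad M_j=\tfrac12(A_{j-1}+A_j),$$
$$S=\frac1n\sum_ik_{Z_i}\otimes k_{Z_i},\qquad \Pi=\sum_{j=1}^JD_j(S-I)M_j .$$
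Note that $ES=I$. Telescoping gives $\Pi+\Pi^*=(S-I)-A(S-I)A$. Thus, for all $h\in H$,
$$\|(I+\Pi)h\|^2+\|S^{1/2}Ah\|^2=\|S^{1/2}h\|^2+\|Ah\|^2+\|\Pi h\|^2 .$$
So there is an orthogonal map $O$ of $H^3$ with
$$O(S^{1/2}h,Ah,\Pi h)=((I+\Pi)h,S^{1/2}Ah,0)\qquad(h\in H).$$
The families $\sqrt n\,O(S^{1/2}f,0,0)$ and $\sqrt n\,(f,0,0)$ have Gram matrices $\hat\Sigma$ and $E\hat\Sigma$. Consequently
$$\rho\le\sqrt n\,\max_f\big(2\|\Pi f\|+\|Af\|+\|S^{1/2}Af\|\big). \tag{3}$$

*Step 3: concentration.* Fix $f$. By (2), $n\|Af\|^2\le2L$. The quantity $n\|S^{1/2}Af\|^2=\sum_i(Af)(Z_i)^2$ is a sum of independent $[0,4]$-valued terms with total mean at most $2L$. By Bernstein's inequality it is at most $CL$ with probability at least $1-e^{-L}$.

Put $r_j=M_jf$. By (2), $|r_j|\le2$ and $\|r_j\|^2\le2^{1-j}$. We have
$$n\Pi f=\sum_i\big(\xi(Z_i)-E\xi(Z)\big),\qquad \xi(Z)=\sum_jr_j(Z)D_jk_Z .$$
The $D_j$ are positive semidefinite, their sum is at most $I$, and $\langle k_Z,D_jk_Z\rangle\le2^j$. For a unit vector $h$ put $b_j=\langle h,D_jh\rangle^{1/2}$. Then
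$$\sum_j b_j^2\le1,\qquad \|D_jh\|\le b_j,\qquad |D_jh(Z)|\le2^{j/2}b_j .$$
By Cauchy–Schwarz, $\|\xi(Z)\|^2\le\sum_j2^jr_j(Z)^2$. Hence $E\|\xi\|^2\le2J\le CL$ and $\|\xi\|^2\le8n/L$.

Finally, $\langle h,\xi\rangle=\sum_j\zeta_j$ with $\zeta_j=r_j(Z)\,D_jh(Z)$. For $j\le l$,
$$E|\zeta_j\zeta_l|\le\|\zeta_j\|_\infty\|r_l\|\,\|D_lh\|\le 3\cdot2^{-(l-j)/2}b_jb_l .$$
Thus $E\langle h,\xi\rangle^2\le C$. By (T), $\|n\Pi f\|\le C\sqrt{nL}$ with probability at least $1-e^{-L}$. Insert these bounds in (3) and take a union bound over $f$. ∎

## 4. The upper bounds

**Proposition 6.** Let $(X_i,Y_i)_{i\le n}$ be i.i.d. with law $\mathrm{Unif}[0,1]\otimes F$, and put
$$\alpha(s,y)=\sum_{i\le n}(1_{X_i\le s}-s)1_{Y_i\le y}.$$
One can construct a continuous centred Gaussian process $G$, independent of $(Y_i)$, with covariance $n(s\wedge s'-ss')F(y\wedge y')$ and
$$\|\alpha-G\|_\infty=O_*\big((\log n)^{d-1/2}\big).$$

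**Proof.** By (S) and (G), the largest oscillations of $\alpha$ and $G$ over cells of the grid of mesh $1/n$ are $O_*(1)$. It suffices to construct $G$ at the $q=(n+1)^{d+1}$ grid points. We then extend it by its conditional law, using fresh randomness.

*The dynamics.* Let $W$ be a Brownian motion in $\mathbb R^{n+q}$, independent of an initial sample $(X_i(0),Y_i)$ with the stated law. Put $X_i(t)=X_i(0)+W_i(t)$ modulo $1$. At each time the configuration has the stated law. We take $X_i=X_i(n)$.

Let $P_\tau$ be the heat semigroup of the circle. Its kernel is
$$p_\tau(x)=1+2\sum_{k\ge1}e^{-2\pi^2k^2\tau}\cos2\pi kx .$$
Put $\kappa(\tau)=p_\tau(0)-1$. Then $\kappa(\tau)\le C\tau^{-1/2}e^{-\tau}$ and $\|p_\tau-1\|_2^2=\kappa(2\tau)$.

For $h_s=1_{[0,s]}-s$ we have $|P_\tau h_s|\le\kappa(\tau)$ and $(P_\tau h_s)'(x)=p_\tau(x)-p_\tau(x-s)$. Itô's formula for the bounded martingales $P_{n-t}h_s(X_i(t))$ gives
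$$\alpha(s,y)=\sum_iP_nh_s(X_i(0))1_{Y_i\le y}+\int_0^na_{s,y}(t)\cdot dW(t). \tag{4}$$
Here the last $q$ coordinates of $a_{s,y}(t)$ are zero, and for $i\le n$ its $i$th coordinate is
$$\big[p_\tau(X_i(t))-p_\tau(X_i(t)-s)\big]1_{Y_i\le y},\qquad \tau=n-t. \tag{5}$$

The first term of (4) is at most $n\kappa(n)\le C$ in absolute value. Let $t_0=n-n^{-2}$. The integral over $[t_0,n]$ is a sum of $n$ independent centred terms bounded by $1$. Its variance is at most $4n\int_0^{n^{-2}}\kappa(2\tau)\,d\tau\le C$. By Bernstein's inequality it is $O_*(1)$.

*Coupling the noise.* The Fourier series gives unit vectors $e_\tau(x)\in\ell^2$ with
$$p_\tau(x-s)-1=\kappa(\tau)\langle e_\tau(x),e_\tau(s)\rangle .$$
Let $\ell=1+\lceil\log_2n\rceil$. Each initial segment of $\{1,\dots,2^{\ell-1}\}$ is a disjoint union of at most $\ell$ dyadic intervals, and each integer lies in $\ell$ dyadic intervals. Hence $1_{z\le j}=\ell\langle u_j,v_z\rangle$ for vectors of norm at most $1$.

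Apply this to coordinates $2,\dots,d$ of $Y_i$ and take tensor products. This writes (5) as $2\kappa(\tau)\ell^{d-1}$ times a function of the form in Lemma 5, with
$$z=\lceil nY_i^{(1)}\rceil,\qquad v=e_\tau(X_i(t))\otimes\bigotimes_{k\ge2}v_{\lceil nY_i^{(k)}\rceil}.$$

Let $\Sigma^\tau$ be the expected Gram matrix of the vectors (5), a formula that makes sense for all $\tau>0$. Lemma 5 provides vectors $b_{s,y}(t)\in\mathbb R^{n+q}$ with Gram matrix $\Sigma^{n-t}$. They are Borel functions of $t$ and the configuration at time $t$, and satisfy
$$\max_{s,y}|a_{s,y}(t)-b_{s,y}(t)|^2\le\kappa(n-t)^2\ell^{2d-2}V_t ,$$
where $V_t=O_*(1)$ uniformly in $t$. In particular $Ee^{cV_t}\le Cn$.

By Jensen's inequality, every deterministic weighted average of the $V_t$ satisfies the same exponential bound, and so is $O_*(1)$. Also $\int_{n^{-2}}^\infty\kappa^2\le C\ell$. Therefore each martingale $\int_0^{t_0}(a_{s,y}-b_{s,y})\cdot dW$ has quadratic variation $O_*(\ell^{2d-1})$.

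A continuous martingale started at zero satisfies
$$P\big(|M|>\sqrt{2VL},\ \langle M\rangle\le V\big)\le2e^{-L}.$$
Taking $V=C\ell^{2d-1}L$, we conclude that
$$\max_{s,y}\Big|\int_0^{t_0}(a_{s,y}-b_{s,y})\cdot dW\Big|=O_*(\ell^{d-1/2}).$$

*The Gaussian process.* The martingales $\int b_{s,y}\cdot dW$ have deterministic covariations. Their values at $t_0$ are therefore jointly Gaussian, independent of the initial configuration, with covariance $\int_{n^{-2}}^n\Sigma^\tau d\tau$.

Add an independent centred Gaussian vector whose covariance is the integral of $\Sigma^\tau$ over $(0,n^{-2})\cup(n,\infty)$. Its variances are bounded, so its maximum is $O_*(1)$. The sum has the required covariance, because
$$\int_0^\infty\!\!\int_0^1(P_\tau h_s)'(P_\tau h_{s'})'\,dx\,d\tau=\int_0^1h_sh_{s'}\,dx=s\wedge s'-ss'.\qquad∎$$

### Proof of Theorem 2

We use induction on the dimension, starting from the theorem of [KMT] that $\Delta_n=O_*(1)$ is achievable for $d=1$.

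Write the sample points as $(X_i,Y_i)\in[0,1]\times[0,1]^{d-1}$. Their empirical process is $\alpha(s,y)+s\,\mathbb S'_n(y)$, where $\mathbb S'_n$ is the empirical process of the $Y_i$. Take $G$ from Proposition 6, applied in dimension $d-1$. By induction, couple $\mathbb S'_n$ with $\mathbb K'_n$, and take $\mathbb K'_n$ conditionally independent of $G$ given $(Y_i)$.

Since $G$ is independent of $(Y_i)$, it is independent of $\mathbb K'_n$. Thus $G(s,y)+s\,\mathbb K'_n(y)$ is Gaussian with the covariance of $\mathbb K_n$. The error is $O_*((\log n)^{d-3/2})$. ∎

### Proof of Theorem 1

Put $\Lambda=(\log n)^{d-1/2}$ and apply Proposition 6 with sample size $N=n^2$. Let $\nu(s)=\#\{i:X_i\le s\}$. Form $\mathbb S_k$ from the $Y_i$ listed in increasing order of $X_i$. This list is again i.i.d.

The Gaussian processes
$$G_1(s)=G(s,\mathbf 1),\qquad G^\circ(s,y)=G(s,y)-F(y)G_1(s)$$
are uncorrelated, hence independent. Uniformly in $s$ and $y$,
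$$\nu(s)-Ns=G_1(s)+O_*(\Lambda),\qquad \mathbb S_{\nu(s)}(y)-s\,\mathbb S_N(y)=G^\circ(s,y)+O_*(\Lambda). \tag{6}$$

Using fresh randomness, draw $X'=(X_i')$ from the conditional law of $(X_i)$ given $G_1$. Then $X'$ is a uniform sample independent of $G^\circ$. Its counting function $\nu'$ also satisfies the first relation in (6), so $\|\nu-\nu'\|_\infty=O_*(\Lambda)$. The increments of $\mathbb S$ are bounded by $1$, so the second relation holds with $\nu'$ as well.

For $s\in\{1/N,\dots,1\}$ put $a_s=(1_{X_i'\le s})_{i\le N}$, padded with $N$ zeros. Lemma 5 with $u=v=1$ gives vectors $b_s\in\mathbb R^{2N}$, depending only on $X'$, such that
$$b_s\cdot b_{s'}=N(s\wedge s'),\qquad \max_s|a_s-b_s|^2=O_*(1).$$
Let $\mathbf B$ be a vector of $2N$ independent $F$-bridges, independent of $X'$. Conditionally on $X'$, the process $(b_s-sb_1)\cdot\mathbf B$ has the law of $G^\circ$ at these times. By gluing, we may assume that it equals $G^\circ$ there.

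Form $\mathbb K_k$ from the first $N$ bridges, listed in increasing order of $X'_i$. They are i.i.d., and $a_s\cdot\mathbf B=\mathbb K_{\nu'(s)}$. Given $X'$, the process $(a_s-b_s)\cdot\mathbf B$ is $|a_s-b_s|$ times a bridge, so its supremum is $O_*(1)$ by (G). We obtain
$$\max_s\big\|(\mathbb S-\mathbb K)_{\nu'(s)}-s(\mathbb S-\mathbb K)_N\big\|_\infty=O_*(\Lambda). \tag{7}$$

Let $L=\log n+x$. If $L>n$, the required bound follows from $\|\mathbb S_k\|_\infty\le n$ and (G). Suppose $L\le n$. For $k\le n$, let $s_k$ be the first grid time with $\nu'(s_k)\ge k$. By (S), (G) and Chernoff bounds, the following hold together with probability at least $1-e^{-x}/2$:

- $\nu'(s_k)-k\le CL$ and $s_k\le Cn/N$ for all $k\le n$;
- $\|\mathbb S_N\|_\infty\le C\sqrt{NL}$;
- $\|\mathbb K_l-\mathbb K_k\|_\infty\le C\sqrt{|l-k|L}$ for all $0\le k,l\le N$.

On this event, replacing $\nu'(s_k)$ by $k$ in (7) costs at most $CL$. Dropping the term $s_k(\mathbb S-\mathbb K)_N$ costs at most $C\sqrt L$. This proves the inequality.

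For the almost sure statement, concatenate independent couplings on blocks of lengths $n_j=2^{2^j}$. By Borel–Cantelli, the error within block $j$ is $O(2^{j(d+1/2)})$. These errors sum geometrically, and $2^j\le C\log n$ when $n$ lies in block $j$. ∎

## 5. The sharp lower bound

We construct a Lipschitz functional that detects the skewness of Poisson counts at about $\log^2\lambda$ pairs of scales, each with weight about $(\log\lambda)^{-1/2}$.

In this section, functions on $[0,1]^2$ are bounded and vanish on the axes. Let $W$ be the Brownian sheet. Let $\mathcal P_\lambda$ be the centred counting function of a Poisson process of intensity $\lambda$ on the square.

**Proposition 7.** For large $\lambda$ there is a functional $\Psi$, depending on finitely many values of its argument, such that
$$\Psi(0)=0,\qquad|\Psi(X)-\Psi(X')|\le\|X-X'\|_\infty,$$
$$E\Psi(\mathcal P_\lambda)-E\Psi(\sqrt\lambda\,W)\ge c(\log\lambda)^{3/2}.$$

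**Proof.** Let $\varepsilon>0$ be a small absolute constant, fixed at the end. The constants $C$ and $K$, and those implicit in $O(\cdot)$, do not depend on $\varepsilon$ or $\lambda$. We take $\lambda$ large in terms of $\varepsilon$. Put
$$M=10\sqrt{\log\lambda},\qquad\beta=\varepsilon/M,\qquad N=\Big\lfloor\frac{\log\lambda}{8\log(1/\varepsilon)}\Big\rfloor .$$

A *cell* is a pair $R=(v,w)$ of binary words of lengths less than $N$. Write $|R|=|v|+|w|$ and $R^+=(v1,w1)$. There are at most $4^N\le\lambda$ cells.

Write $R\preceq S$ if both words of $R$ are prefixes of those of $S$. In that case $m$ denotes $|S|-|R|$. A cell has at most $m+1$ ancestors and at most $(m+1)2^m$ descendants at distance $m$.

### Step 1: a family of probability measures

Given parameters $\theta_R\in[0,\beta]$, we define a law $\mu=\mu_\theta$ on $\{0,1\}^N\times\{0,1\}^N$. We write $\mu(v,w)$ for the probability that the two words begin with $v$ and $w$. Conditionally on this event, $p_{(v,w)}$ and $q_{(v,w)}$ will be the probabilities that the next digit of the first and of the second word is $1$.

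Let $\chi(p)=1-16(p-\frac12)^2$ and $\chi_R=\chi(p_R)\chi(q_R)$. Start from $p_{(v,\emptyset)}=q_{(\emptyset,w)}=\frac12$. For a cell $R=(v,w)$ set
$$p_{(v,w1)}=p_R+\frac{\theta_R\chi_R}{q_R},\qquad p_{(v,w0)}=p_R-\frac{\theta_R\chi_R}{1-q_R},$$
$$q_{(v1,w)}=q_R+\frac{\theta_R\chi_R}{p_R},\qquad q_{(v0,w)}=q_R-\frac{\theta_R\chi_R}{1-p_R}.$$
All these numbers stay in $[\frac14,\frac34]$, because $\chi(p)\le8\operatorname{dist}(p,\{\frac14,\frac34\})$ there and $\beta\le1/32$.

Appending one digit to each word gives the same four masses in either order. Hence the masses are consistent and define a probability measure. It satisfies
$$\mu(R^+)=\mu(R)(p_Rq_R+\theta_R\chi_R),\qquad 4^{-m}\mu(R)\le\mu(S)\le\mu(R)\quad(R\preceq S). \tag{8}$$

Condition on the first word beginning with $v$, and reveal the second word digit by digit. Then $p_{(v,w)}$ is a martingale started at $\frac12$ with increments at most $4\beta$. Its variance is at most $16\beta^2N\le16\varepsilon^2$. The same holds for $q$. Therefore
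$$\sum_R\mu(R)=N^2,\qquad\sum_R\mu(R)(1-\chi_R)\le C\varepsilon^2N^2. \tag{9}$$

Let $\Theta_S=(p_S,q_S,\log\mu(S),\theta_S)$ and $\partial_A=\partial/\partial\theta_A$. Each of the first three components of $\Theta_S$ is either constant or a function of $\Theta_{S'}$ for a parent $S'$. Only finitely many functions occur, and their first and second derivatives are bounded.

The chain rule and induction on $|S|$ give an absolute constant $K\ge4$ such that, componentwise,
$$|\partial_A\Theta_S|\le K^{|S|-|A|},\qquad|\partial_A\partial_B\Theta_S|\le K^{2|S|-|A|-|B|}. \tag{10}$$
These derivatives vanish unless the differentiating cells are $\preceq S$. The derivatives of $\mu(S)$ and $\mu(S^+)$ satisfy the same bounds multiplied by $C\mu(S)$.

### Step 2: the functional

Let $\pi(v)=\sum_iv_i\varepsilon^{2i}$. For $|v|<N$ put
$$I_v=(\pi(v),\pi(v1)],\qquad G_v=(\pi(v01\cdots1),\pi(v1)],$$
where $v01\cdots1$ has length $N$. The $G_v$ are the disjoint gaps between consecutive points of $\pi(\{0,1\}^N)$. The length of $G_v$ lies between $\frac12\varepsilon^{2|v|+2}$ and $\varepsilon^{2|v|+2}$. The interval $I_v$ is the union of $G_v$ and the gaps $G_{v'}$ with $v'$ beginning with $v0$.

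For $R=(v,w)$ put $\sigma_R^2=\lambda|G_v||G_w|$. Then
$$\sigma_R^2\ge\sqrt\lambda/4,\qquad\sigma_S/\sigma_R\le2\varepsilon^m\quad(R\preceq S). \tag{11}$$
Given $X$, let $\sigma_Ry_R$ and $\sigma_R\xi_R$ be its rectangular increments over $G_v\times G_w$ and $I_v\times I_w$. Thus $\sigma_R\xi_R$ is the sum of $\sigma_Sy_S$ over a set of cells $S\succeq R$ that includes $R$.

For $u=(u_R)$ with entries in $[0,1]$, take $\mu=\mu_{\beta u}$ and define
$$J(u,y)=\sum_R\sigma_R\xi_R\,\mu(R^+)-\frac\beta2\sum_R\sigma_Ru_R^2\,\mu(R),\qquad\Psi=\max_uJ(u,y).$$
For $s\in\{0,1\}^N$, the interval $(0,\pi(s)]$ is the disjoint union of the $I_v$ with $v1$ a prefix of $s$. So the first sum in $J$ equals $\int X(\pi(s),\pi(t))\,d\mu(s,t)$. Hence $\Psi$ is 1-Lipschitz, and $\Psi(0)=0$.

Differentiation gives $\partial J/\partial u_R=\beta\sigma_R\mu(R)(h_R-u_R)$, where
$$h_R(u,y)=\chi_R\xi_R+\sum_{S\succ R}\frac{\sigma_S}{\sigma_R}\Big[\xi_S\frac{\partial_R\mu(S^+)}{\mu(R)}-\frac{\beta u_S^2}2\,\frac{\partial_R\mu(S)}{\mu(R)}\Big].$$
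Every maximiser therefore satisfies
$$u_R=\psi(h_R(u,y)),\qquad\psi(z)=\min(1,\max(0,z)). \tag{12}$$

By (8) and (10), the two quotients with denominator $\mu(R)$ are $O(K^m)$. Their $\theta_A$-derivatives are $O(K^mK^{|S|-|A|})$ and vanish unless $A\preceq S$. We draw two consequences.

First, express $\xi$ in terms of $y$. At most $(m+1)^2\le4^m$ cells lie between $R$ and $S$, so (11) gives
$$h_R=\chi_Ry_R+\eta_R,\qquad\eta_R=c_R+\sum_{S\succ R}c_{RS}\,y_S,\qquad|c_R|\le C\varepsilon,\quad|c_{RS}|\le C(4K\varepsilon)^m. \tag{13}$$
The coefficients depend on $u$ but not on $y$.

Second, call $y$ *good* if $\max_R|y_R|\le M$. For good $y$ we have $\max_R|\xi_R|\le CM$. Since $\beta M=\varepsilon$,
$$\Big|\frac{\partial h_R}{\partial u_A}\Big|\le C\varepsilon\sum_{S\succeq R,\ S\succeq A}(K\varepsilon)^{|S|-|R|}K^{|S|-|A|}. \tag{14}$$

### Step 3: the response to one coordinate

Fix a good $y$ and a maximiser $u$. The quantities $\mu,\chi,\eta$ below are evaluated at $(u,y)$.

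Fix a cell $R$. Obtain $y'$ from $y$ by replacing $y_R$ with $z\in[-M,M]$, and put $\tau=z-y_R$. Let $u'$ be any maximiser for $y'$. Define
$$\omega_A=(2K)^{|A|-|R|},\qquad H=\max_A|u'_A-u_A|/\omega_A .$$
Note that
$$\sum_{A\preceq S}K^{|S|-|A|}\omega_A\le4\omega_S. \tag{15}$$
By (14) and (15), for every cell $A$,
$$|h_A(u',y')-h_A(u,y')|\le C\varepsilon H\omega_A\sum_{m\ge0}(m+1)(4K^2\varepsilon)^m\le C\varepsilon H\omega_A .$$
By (13), the difference $h_A(u,y')-h_A(u,y)$ equals $\chi_R\tau$ for $A=R$. For $A\ne R$ its absolute value is at most $C\varepsilon|\tau|\omega_A$.

As $\psi$ is 1-Lipschitz, (12) gives $H\le|\tau|+C\varepsilon H$ for small $\varepsilon$. Hence $H\le2|\tau|$. Substituting this back yields
$$|u'_A-u_A|\le C\varepsilon|\tau|\omega_A\quad(A\ne R),\qquad u_R'=\psi(\chi_Rz+\eta_R)+O(\varepsilon|\tau|). \tag{16}$$

The function $J(u,\cdot)$ is affine. Write its slope in $y_R$ as $\sigma_RQ(u)$. For $R=(v,w)$, the number $Q(u)\in[0,1]$ is the $\mu$-probability that $(0,\pi(s)]\times(0,\pi(t)]$ contains $G_v\times G_w$. It is also the sum of $\mu(S^+)$ over a fixed set of cells $S\preceq R$ that includes $R$.

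Pass from $u$ to $u'$. By (10), (15) and (16), each component of $\Theta_S$ with $S\preceq R$ changes by at most $C\beta\varepsilon|\tau|\omega_S\le1$. The only exception is the component $\theta_R$. By (8) and $K\ge4$,
$$\sum_{S\preceq R}\mu(S)\omega_S\le4\mu(R).$$
The formula for $\mu(S^+)$ in (8) now gives
$$Q(u')-Q(u)=\beta\mu(R)\big[\chi_R(u_R'-u_R)+O(\varepsilon|\tau|)\big].$$

The function $z\mapsto\Psi(y')$ is convex. Write its derivative as $\sigma_Rg_R(z)$. Wherever the derivative exists, $g_R(z)=Q(u')$. Using (16), for almost every $z\in[-M,M]$ we obtain
$$\big|g_R(z)-\gamma_R-\beta\mu(R)\psi(z)\big|\le C\beta\mu(R)\,e_R\,(1+|z|). \tag{17}$$
Here $\gamma_R=Q(u)-\beta\mu(R)\chi_Ru_R\in[-1,1]$ does not depend on $z$, and
$$e_R=\varepsilon(1+|y_R|)+(1-\chi_R)+|\eta_R| .$$

The same measure $\mu$ appears in (17) for every $R$. By (8), (9) and (13),
$$\sum_R\mu(R)e_R\le C\varepsilon\sum_S\mu(S)(1+|y_S|)\le C\varepsilon\big(N^2+V(y)\big), \tag{18}$$
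where $V(y)=\max_{s,t\in\{0,1\}^N}\sum_{S\preceq(s,t)}|y_S|$.

### Step 4: interpolation

Under $\sqrt\lambda W$ the $y_R$ are independent standard normal variables. Denote their distribution function by $\Phi$ and their density by $\varphi$. Under $\mathcal P_\lambda$ they are independent standardised Poisson variables with parameters $\sigma_R^2$. Denote their distribution functions by $F_R$.

Put $D_R=\sigma_R(\Phi-F_R)$. The means agree, so $\int D_R=0$. We need three further facts.

(a) $|D_R(z)|\le C(1+|z|)^{-3}$. This is the nonuniform Berry–Esseen inequality [Na], applied to a sum of $\lceil\sigma_R^2\rceil$ i.i.d. Poisson variables.

(b) By Bernstein's inequality and (11), both laws satisfy $P(|y_R|>z)\le2e^{-Mz/3}$ for $z\ge M$. Hence $P(|y_R|>M)$ and $\int_{|z|>M}|D_R|$ are at most $\lambda^{-30}$.

(c) As $\sigma_R\to\infty$,
$$\int\psi D_R\to c_0:=\frac{\varphi(0)-\varphi(1)}6>0.$$
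Indeed, expanding the Poisson characteristic function shows that the Fourier transform of $D_R$ converges pointwise to that of $\varphi''/6$. By (a), $D_R\to\varphi''/6$ weakly in $L^2$. Again by (a), the convergence holds against bounded functions. Finally, $\int\psi\varphi''=\varphi(0)-\varphi(1)$.

For $t\in[0,1]$, let $y^t$ have independent coordinates with distribution functions $tF_R+(1-t)\Phi$. The expectation $E\Psi(y^t)$ is a polynomial in $t$. Differentiating and integrating by parts gives
$$\frac d{dt}E\Psi(y^t)=E\sum_R\int g_R(z)D_R(z)\,dz,$$
where $g_R$ is computed from $y=y^t$.

If $y^t$ is good, then (9), (17), (18) and (a)–(c) show that the sum is at least
$$\tfrac12c_0\beta N^2-C\beta\varepsilon\big(N^2+V(y^t)\big)-3\lambda^{-29}.$$
The vector $y^t$ fails to be good with probability at most $\lambda^{-29}$. In every case the sum is at least $-C\lambda$, since $0\le g_R\le1$.

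We have $Ee^{|y^t_S|}\le C$, and each sum in the definition of $V$ has $N^2$ independent terms. Thus
$$EV(y^t)\le\log\big(4^NC^{N^2}\big)\le CN^2 .$$
Now fix $\varepsilon$ sufficiently small. For large $\lambda$ the derivative is at least $c_0\beta N^2/4\ge c(\log\lambda)^{3/2}$, for all $t$. Integrating over $t$ completes the proof. ∎

### Proof of Theorem 3

We average $\Psi$ over many strips, which turns the gap in expectation into a gap with high probability.

Let $r=\lceil n^{3/4}\rceil$ and $\lambda=n/r$. For $j\le r$ put
$$X^j(s,t)=X\Big(s,\frac{j-1+t}r\Big)-X\Big(s,\frac{j-1}r\Big),$$
and define
$$\bar\Psi(X)=\frac1r\sum_j\Psi(X^j),\qquad[X]=\frac1r\sum_j\|X^j\|_\infty .$$
Then
$$|\bar\Psi(X)-\bar\Psi(X')|\le[X-X']\le2\|X-X'\|_\infty. \tag{19}$$
All estimates below hold with probability $1-O(n^{-3})$.

The strips of $\mathcal P_n$ are i.i.d. copies of $\mathcal P_\lambda$, and those of $\sqrt nW$ are i.i.d. copies of $\sqrt\lambda W$. In both cases $|\Psi(X^j)|\le\|X^j\|_\infty$ has $L^p$ norm at most $C_p\lambda$. By the Marcinkiewicz–Zygmund inequality, $\bar\Psi-E\bar\Psi$ has $L^p$ norm at most $C_p\lambda/\sqrt r\le C_pn^{-1/8}$. Taking $p=24$ gives
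$$\bar\Psi(\mathcal P_n)=E\Psi(\mathcal P_\lambda)+O(1),\qquad\bar\Psi(\sqrt nW)=E\Psi(\sqrt\lambda W)+O(1).$$

Each of the four processes in the theorem can be realised within $[\cdot]$-distance $O(\log n)$ of the corresponding one of these two.

- **The bivariate empirical process.** Add or delete points of the Poisson sample, of size $\nu$, to leave $n$ points. The distance is at most $|\nu-n|/r\le1$.

- **The sequential process $\mathbb S_{\lfloor ns\rfloor}(t)$.** Replace the first coordinates of these $n$ points by their ranks divided by $n$. By the Dvoretzky–Kiefer–Wolfowitz inequality, each point moves by at most $n^{-1/3}$. Cut each strip into rectangles of width at most $n^{-1/3}$. Each has expected count at most $1$, so all contain $O(\log n)$ points. The additional distance is therefore $O(\log n)$.

- **The two Gaussian processes.** Use $\sqrt n\,(W(s,t)-stW(1,1))$ and $\sqrt n\,(W(s,t)-tW(s,1))$. The subtracted terms have $[\cdot]$-size at most $\sqrt n\,\|W\|_\infty/r\le1$. Rounding $s$ down to a multiple of $1/n$ in the second process costs $O(\log n)$ by (G).

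So $\bar\Psi$ equals $E\Psi(\mathcal P_\lambda)+O(\log n)$ on either empirical process, and $E\Psi(\sqrt\lambda W)+O(\log n)$ on either Gaussian process. These statements concern only the marginal laws, so they hold under every coupling. Proposition 7 and (19) give the theorem. ∎

## 6. Proof of Theorem 4

We use the following estimate for the Brownian sheet $W$ on $[0,1]^k$. It is stated in [W, Corollary 1.4], where an earlier proof is credited to Neumayer and Ullrich. For small $\delta$,
$$P(\|W\|_\infty\le\delta)\le\exp\big(-c_k\,\delta^{-2}\log^{2k-1}(1/\delta)\big). \tag{20}$$

Take $k=d$ for $\Delta_n$ and $k=d+1$ for $\Delta_n^*$, so that $k\ge3$. By gluing, write the Gaussian process as
$$\sqrt n\,\big(W(y)-F(y)W(\mathbf 1)\big)\qquad\text{or}\qquad\sqrt n\,\big(W(j/n,y)-F(y)W(j/n,\mathbf 1)\big),\quad j\le n .$$
Round the sample points up to the grid of mesh $1/n$. Round the number $\sqrt nW(\mathbf 1)$, or the numbers $\sqrt nW(j/n,\mathbf 1)$, to integers.

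By (S) and (G), outside an event of probability $O(n^{-3})$ these integers lie in $[-n,n]$ and the rounding costs $O(\log n)$. Passing from the times $j/n$ to continuous time also costs $O(\log n)$. The rounded data then take at most $e^{Cn\log n}$ values.

Put $\Lambda=c(\log n)^{k-1}$. If the coupling error is at most $\Lambda$, then, outside the exceptional event, $\sqrt nW$ lies within $2\Lambda$ of one of $e^{Cn\log n}$ deterministic functions. By Anderson's inequality and (20), this has probability at most
$$\exp\big(Cn\log n-c'c^{-2}n\log n\big),$$
where $c'>0$ depends only on $k$. Choosing $c$ small proves the theorem. ∎
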